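\documentclass[12pt,aps,prl]{revtex4}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Exact Aging Laws for a Dilute Lennard-Jones Mixture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a three-dimensional Lennard-Jones mixture with Brownian dynamics ages after a quench, in the limit of low density and low final temperature $T$. For the full potential the relaxation time of the two-time intermediate scattering function grows with the waiting time as $t_w^{3/5}$. For a potential truncated at a distance of order $T^{-1/6}$ it grows as $t_w^{1/2}$, and the scattering function converges to a master curve. This curve has no adjustable parameter and is an integral transform of the profile of a Ginzburg-Landau vortex.
\end{abstract}

\pacs{61.43.Fs, 61.20.Lc, 05.40.Jc, 64.70.Pf}

\maketitle

Three decades of simulations have given a detailed picture of aging in model glass-formers. Kob and Barrat \cite{KB} quenched a dense binary Lennard-Jones liquid and found that its two-time scattering function can be written as
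\begin{equation}
C_q(t_w,t_w+t)=C_q^{st}(t)+C_q^{ag}\left(\frac{h(t_w+t)}{h(t_w)}\right),
\label{form}
\end{equation}
with a relaxation time $t_r\sim t_w^\alpha$, $\alpha\approx0.88$. Later work has asked whether $\alpha<1$ is a transient effect \cite{sub}, has tested descriptions in terms of a material time \cite{material}, and has extended the study to attractive colloids and to lower densities \cite{low}. In these studies the exponents and master curves are fitted over a finite time window. Proofs of aging exist for mean-field spin glasses and kinetically constrained models \cite{proofs}, but to our knowledge neither an exponent nor a master curve has been obtained rigorously from the equations of motion of a Lennard-Jones system. In this work we obtain both, in three dimensions. We do so at low density and low temperature, and our proof does not cover the dense liquid of Ref.~\cite{KB}.

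In this regime the system ages because its particles aggregate. The rate equations for aggregation and the capture radius of an attractive potential go back to Smoluchowski and Fuchs \cite{Smol}. Growth exponents can be anticipated from them by power counting \cite{counting}, and scattering functions have been computed from measured cluster sizes \cite{Suarez}. Two things are needed to turn this picture into a proof. First, the existing derivations of the rate equations \cite{Lang} postulate irreversible sticking, which here has to be deduced from a reversible dynamics. Second, convergence to a scaling form is known only for special reaction kernels, notably the solvable ones and small perturbations of the constant one \cite{Menon}, and the kernel we meet is not among them.

The model is a binary mixture of $N$ particles in a periodic cube of side $L$, at density $\rho=N/L^3$. The pair potential $4\epsilon_{ij}[(\sigma_{ij}/r)^{12}-(\sigma_{ij}/r)^6]$ is truncated and shifted at $r_c\le L/2$. The positive parameters $\epsilon_{ij}$ and $\sigma_{ij}$ depend on the species of $i$ and $j$, and may for instance be those of Ref.~\cite{KA}. The system starts in equilibrium at any fixed temperature $T_i$. It then evolves at temperature $T$ according to
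\begin{equation}
d{\bf r}_i=-\nabla_iU\,dt+\sqrt{2T}\,d{\bf B}_i ,
\end{equation}
where $U$ is the total potential energy and the ${\bf B}_i$ are independent Brownian motions. The repulsive core keeps the particles from ever meeting \cite{Krylov}. As in Ref.~\cite{KB}, we study
\begin{equation}
C_q(t_w,t_w+t)=\frac1N\Big\langle\sum_{i=1}^N e^{i{\bf q}\cdot({\bf r}_i(t_w+t)-{\bf r}_i(t_w))}\Big\rangle ,
\end{equation}
with ${\bf q}\ne0$ a wave-vector of the box.

The attraction is comparable to $T$ at the distance $\ell=T^{-1/6}$. We put $\Lambda=L/\ell$ and $\kappa=r_c/\ell$ and consider two cases. For the \emph{truncated} potential $\kappa$ is any fixed positive number. For the \emph{full} potential $r_c=L/2$, so that $\kappa\to\infty$. In both cases we take the limit
\begin{equation}
T\to0,\qquad \Lambda\to\infty,\qquad T\ln L\to0,\qquad q\to0
\label{limit}
\end{equation}
at fixed $N$, keeping constant the reduced times
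\begin{equation}
\tau=4\pi\rho T\ell\,t_w>0,\qquad x=q^2Tt .
\end{equation}
An example is $\rho=T$, with $q$ of the order of the inverse interparticle distance. We then let $N\to\infty$ at fixed composition.

Our result is that $C_q$ has a limit ${\cal C}(\tau,x)$, which does not depend on $T_i$ and has the following properties. For the full potential there are constants $c_1,c_2>0$ such that
\begin{equation}
\exp\left(-c_1x/\tau^{3/5}\right)\le{\cal C}(\tau,x)\le c_2\tau^{3/5}/x\qquad(\tau\ge1,\ x>0).
\label{res1}
\end{equation}
Hence the time at which ${\cal C}$ reaches any given value in $(0,1)$ lies between two constant multiples of $\tau^{3/5}/q^2T$, and $\alpha=3/5$.

For the truncated potential, let $W(z)<0$ solve
\begin{equation}
(zW')'=e^W-1,\qquad \lim_{z\to0}zW'=1,\qquad \lim_{z\to\infty}W=0 .
\label{vortex}
\end{equation}
With $z=r^2/4$ this is the radial equation for a single Ginzburg-Landau vortex at critical coupling, $e^W$ being the squared order parameter. It has a unique solution \cite{Taubes}. Put $\omega=\lim_{z\to0}e^W/z$. Then
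\begin{equation}
\lim_{\tau\to\infty}\ \sup_{x\ge0}\left|{\cal C}(\tau,x)-\Phi\left(\frac{x}{\sqrt{2\kappa\tau/\omega}}\right)\right|=0,
\label{res2}
\end{equation}
where, with $J_1$ the Bessel function,
\begin{equation}
\Phi(x)=1-\frac1\omega\int_0^\infty\sqrt{\frac xz}\,J_1\big(2\sqrt{xz}\big)\,\frac{d e^{W}}{dz}\,dz .
\label{Phi}
\end{equation}

Our strategy is to show in turn that clusters do not break, that they meet at explicit rates, and that the resulting rate equations have the stated behavior. We use the coordinates ${\bf y}_i={\bf r}_i/\ell$ and the time $s=Tt/\ell^2$, in which a free particle has unit diffusion constant and the relevant times are of order $\Lambda^3$. With ${\bf y}_{ij}={\bf y}_i-{\bf y}_j$ and $A_{ij}=4\epsilon_{ij}\sigma_{ij}^6$, the force of $j$ on $i$ is
\begin{equation}
{\bf f}_{ij}=-6A_{ij}\frac{{\bf y}_{ij}}{y_{ij}^8}\left[1-2\Big(\frac{\sigma_{ij}}{\ell y_{ij}}\Big)^6\right]\qquad(y_{ij}<\kappa).
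\end{equation}
Positive constants, written $c,c'$ or implied by $\lesssim$, may depend on $N$, $\tau$, $x$ and the model, but not on $T$, $L$ or $q$. Dependence on a further parameter $\eta$ is shown by a subscript.

We begin with the stability of a cluster. Consider a set of particles with center of mass ${\bf Y}$ and moment of inertia $I=\sum_i|{\bf y}_i-{\bf Y}|^2$, all of whose mutual distances are below $\kappa$. The drift of $I$ has no definite sign because of the repulsive cores. We remove their contribution with a construction that Graf introduced in scattering theory \cite{Graf}.

For a partition $\pi$ of the set into $|\pi|$ blocks $P$ with centers ${\bf Y}_P$, let $I_\pi=\sum_P|P|\,|{\bf Y}_P-{\bf Y}|^2$. Then $I-I_\pi$ is the sum of the moments of inertia of the blocks. Define
\begin{equation}
g=\max_\pi\big(I_\pi+\delta^2\vartheta^{|\pi|}\big),\qquad
\vartheta=\frac1{100N},\qquad \delta=\vartheta^{-N/2}\,\frac{\max\sigma_{ij}}{\ell}.
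\end{equation}
Let $\pi$ realize the maximum and put $r_\pi=\delta\vartheta^{|\pi|/2}$. Comparison with the partition into single particles gives $I-I_\pi\le r_\pi^2$, so every particle is within $r_\pi$ of the center of its block. Joining two blocks $P$ and $Q$ lowers $I_\pi$ by at most $N|{\bf Y}_P-{\bf Y}_Q|^2/2$ and raises the second term by at least $50Nr_\pi^2$. Therefore $|{\bf Y}_P-{\bf Y}_Q|\ge10r_\pi$.

Let $\bar g$ be the average of $g$ over shifts of the configuration, with a smooth symmetric weight supported in a ball of radius $\delta\vartheta^{N/2}$. Since $0\le g-I\le\delta^2$, we have
\begin{equation}
I\le\bar g\le I+2\delta^2,\qquad |\nabla\bar g|^2\lesssim I+\delta^2,\qquad \Delta\bar g\lesssim1 .
\end{equation}
The gradient $\nabla_i\bar g$ is the average of $2({\bf Y}'_P-{\bf Y}')$. Here primes refer to the shifted configuration, and $P$ is the block containing $i$ in its maximizing partition. Forces inside a block thus cancel in $\sum_{i,j}\nabla_i\bar g\cdot{\bf f}_{ij}$.

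If $i\in P$ and $j\in Q\ne P$, then ${\bf y}_{ij}$ differs from ${\bf Y}'_P-{\bf Y}'_Q$ by at most $4r_\pi$. It follows that $y_{ij}\ge6\sigma_{ij}/\ell$, so the force is attractive, and that ${\bf y}_{ij}\cdot({\bf Y}'_P-{\bf Y}'_Q)\ge y_{ij}^2/4$. Such a pair contributes at most $-cy_{ij}^{-6}$. There is at least one such pair if $I\ge4\delta^2$, because a single block requires $I'\le\delta^2\vartheta$. If the forces from outside the set are bounded by $f_{ext}$, the generator ${\cal L}$ of the dynamics therefore satisfies
\begin{equation}
{\cal L}\bar g\le c'\Big(1+f_{ext}\sqrt{I+\delta^2}\Big)-cI^{-3}\,{\bf 1}(I\ge4\delta^2).
\label{virial}
\end{equation}

This inequality has two consequences. Suppose first that $f_{ext}$ stays bounded as $T\to0$ and that initially $I\le4\delta^2$. Take $\lambda$ to be a small multiple of $\delta^{-8}$. For small $T$, ${\cal L}e^{\lambda\bar g}$ is negative when $4\delta^2\le I\le8\delta^2$, and is $\lesssim\delta^{-14}e^{6\lambda\delta^2}$ when $I\le4\delta^2$. By optional stopping, the probability that $I$ reaches $8\delta^2$ within a time of order $\Lambda^3$ is
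\begin{equation}
\lesssim\Lambda^3\delta^{-14}e^{-2\lambda\delta^2}\lesssim L^3T^{-3}e^{-c/T},
\label{bound}
\end{equation}
which vanishes in the limit (\ref{limit}). We call a set with $I<8\delta^2$ \emph{compact}.

Suppose next that $f_{ext}\lesssim1$ and that initially $I\lesssim\eta^2$, where $\eta$ is small and fixed. Then $\bar g+c\eta^{-3}s$ is a supermartingale until $I$ leaves the interval $(4\delta^2,\eta)$. The probability of leaving at the upper end is $O(\eta)$, and the mean exit time is $O(\eta^5)$. Thus $I$ falls to $4\delta^2$ within unit time with probability $1-O(\eta)$. Neither conclusion requires any knowledge of the internal structure of the cluster.

We now turn to the encounters between clusters. Initially every particle counts as a cluster, and two clusters are declared merged when their centers come within the distance $\eta$. We follow the system from one merger to the next, starting from a state in which all clusters are compact and their centers are at least $d$ apart. Below, $o(1)$ refers to the limit (\ref{limit}) followed by $d\to\infty$, at fixed $\eta$. The initial state is of this kind with probability $1-o(1)$, since its density with respect to the uniform measure stays bounded as $L\to\infty$. By Eq.~(\ref{bound}), clusters stay compact until they merge, again with probability $1-o(1)$.

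Let cluster $a$ contain $m_a$ particles, and put $A_{ab}=\sum_{i\in a,j\in b}A_{ij}$. We compare the centers with the \emph{point model}
\begin{equation}
d{\bf Y}_a=-m_a^{-1}\nabla_aV\,ds+\sqrt{2/m_a}\,d{\bf B}_a,\qquad V=\sum_{a<b}v_{ab}(|{\bf Y}_a-{\bf Y}_b|).
\end{equation}
Here $v_{ab}(r)=-A_{ab}(r^{-6}-\kappa^{-6})$ for $\eta\le r\le\kappa$, continued by constants on both sides. This diffusion is uniformly elliptic and reversible with respect to $e^{-V}$, with $|V|\lesssim_\eta1$. For such a diffusion the transition density in infinite space is bounded at all times by a constant times that of a Brownian motion. Both this constant and the diffusion constant depend only on the dimension, the ellipticity and $\sup|V|$ \cite{Aronson}.

Let $\xi$ and $\xi'$ be the separation vectors of two different pairs, with initial values $\xi_0$ and $\xi'_0$. Periodizing the Gaussian bound shows that the density of $\xi$ is $\lesssim_\eta\Lambda^{-3}$ for $s\ge\Lambda^2$. Integrating it over a time $S\lesssim\Lambda^3$ gives, for $f,f'\ge0$,
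\begin{align}
\Big\langle\int_0^Sf(\xi)\,ds\Big\rangle&\lesssim_\eta\int f(\xi)\Big(1+\frac1{|\xi-\xi_0|}\Big)d\xi ,
\label{occ1}\\
\Big\langle\int_0^Sf(\xi)f'(\xi')\,ds\Big\rangle&\lesssim_\eta\iint f(\xi)f'(\xi')\Big(\frac1{\Lambda^{3}}+\frac1{|\xi-\xi_0|^2|\xi'-\xi'_0|^2}\Big)d\xi\,d\xi' .
\label{occ2}
\end{align}

The centers of compact clusters obey the equation of the point model up to an extra force. A pair at distance $r\ge\eta$ contributes to this force at most
\begin{equation}
e(r)\lesssim_\eta\delta r^{-8}+r^{-7}\,{\bf 1}(|r-\kappa|\le6\delta).
\end{equation}
We remove the extra force by a Girsanov change of measure, stopped at the merger or when compactness is lost. The relative entropy of the new measure with respect to the old one is $\lesssim\sum_{a<b}\langle\int_0^S e^2ds\rangle$, evaluated in the point model. It is $o(1)$ by Eq.~(\ref{occ1}), since the spatial integrals of $e^2$ and $e^4$ tend to zero. By Pinsker's inequality, the paths of the centers up to the merger have the law of the point model, with an error $o(1)$ in total variation.

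In the point model the merger rates follow from a test function of the kind used in Ref.~\cite{Lang}. Write the periodic Green function of the unit cube as $1/|{\bf z}|+H({\bf z})$, where $H$ is smooth and $\Delta H=4\pi$. For the pair $ab$ set $D_{ab}=1/m_a+1/m_b$ and
\begin{equation}
u(\xi)=R_{ab}\left[\int_{|\xi|}^\infty e^{v_{ab}(r)}\frac{dr}{r^2}+\frac{H(\xi/\Lambda)}\Lambda\right],\qquad
\frac1{R_{ab}}=\int_\eta^\infty e^{v_{ab}(r)}\frac{dr}{r^2}.
\end{equation}
This function is periodic, equals $1+O(1/\Lambda)$ at $|\xi|=\eta$, and satisfies $|u|\lesssim|\xi|^{-1}$ and $|\nabla u|\lesssim|\xi|^{-2}$. The radial term is annihilated by $\Delta-\nabla v_{ab}\cdot\nabla$. Up to the time $\theta$ of the first merger, the drift of $u$ is therefore
\begin{equation}
\frac{4\pi D_{ab}R_{ab}}{\Lambda^3}+O\big(\Lambda^{-2}|\xi|^{-7}\big)+\sum_{\xi'}O\big(|\xi|^{-2}|\xi'|^{-7}\big),
\end{equation}
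where the sum collects the forces from third clusters. By Eqs.~(\ref{occ1}) and (\ref{occ2}), the mean time integral of the error terms is $\lesssim_\eta\Lambda^{-2}+1/d$. Since $u(\xi_0)=O(1/d)$, we obtain for $S$ a fixed multiple of $\Lambda^3$
\begin{equation}
\big\langle u(\xi(\min(S,\theta)))\big\rangle=\frac{4\pi D_{ab}R_{ab}}{\Lambda^3}\,\langle\min(S,\theta)\rangle+o(1).
\label{mart}
\end{equation}

The event $\theta>S$ contributes $O_\eta(1/\Lambda)$ to the left side, by the bound on the density of $\xi$. Suppose instead that $\theta\le S$ and that at time $\theta$ a second pair is within some fixed distance. The drifts are bounded, so with probability at least $1/2$ both pairs then stay within a larger fixed distance for a unit time. By Eq.~(\ref{occ2}) this has probability $o(1)$. At a merger, all other separations therefore diverge in probability.

The left side of Eq.~(\ref{mart}) is consequently, up to $o(1)$, the probability that $\theta\le S$ and that $ab$ is the merging pair. Summing over pairs gives a closed linear integral equation for the distribution function of $\theta/\Lambda^3$, whose solution is exponential. Inserting this solution into Eq.~(\ref{mart}) shows that, in the limit, each pair merges at the constant rate $4\pi D_{ab}R_{ab}/\Lambda^3$.

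Just after a merger the new cluster has $I\lesssim\eta^2$ and the others are far away. With probability $1-O(\eta)$ it reaches $I\le4\delta^2$ within unit time, during which the centers move by $O(1)$. The argument can then be repeated, and there are at most $N-1$ mergers. Up to an error $O(\eta)$, the clusters thus follow the Markov process in which each pair merges at the rate $D_{ab}R_{ab}/N$ per unit of $\tau$.

The scattering function is now easily found. The lag corresponds to the interval $s_x=x/(q\ell)^2$, and $s_x\lesssim\Lambda^2$ because $q\ge2\pi/L$. The limiting merger times have continuous distributions on the scale $\Lambda^3$. With probability $1-O(\eta)-o(1)$, no merger therefore occurs during the lag or in the preceding time $2\Lambda^2$, and the clusters are compact.

Replacing a particle by the center of its cluster then changes the phase in $C_q$ by $O(q\ell\delta)=O(q)$. In the point model the drift contributes to the phase a term of mean modulus $\lesssim_\eta q\ell s_x/\Lambda^3\lesssim\Lambda^{-2}$. The noise contributes a Gaussian phase of variance $2x/m_a$. As $C_q$ does not depend on $\eta$, we may finally let $\eta\to0$. We conclude that $C_q\to N^{-1}\langle\sum_am_ae^{-x/m_a}\rangle$, the average being over the merging process with rates $K_{ab}/N$, where
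\begin{equation}
K_{ab}=\Big(\frac1{m_a}+\frac1{m_b}\Big)R_{ab},\qquad
\frac1{R_{ab}}=\frac1\kappa+\int_{1/\kappa}^\infty e^{-A_{ab}(z^6-\kappa^{-6})}dz .
\label{kernel}
\end{equation}

For the full potential $R_{ab}=A_{ab}^{1/6}/\Gamma(7/6)$. For the truncated one $1/\kappa\le1/R_{ab}\le1/\kappa+\kappa^5/(6A_{ab})$. Since $A_{ab}$ lies between two multiples of $m_am_b$, in both cases $R_{ab}$ lies between two multiples of $(m_am_b)^\beta$, with $\beta=1/6$ and $\beta=0$ respectively.

From here on $a$ denotes the type of a cluster, i.e.\ its numbers of particles of the two species, and constants depend only on the model. We use a theorem of Norris \cite{Norris}. It applies if $K_{ab}\le\varphi_a\varphi_b$ with $\varphi$ and $\varphi^2$ subadditive, and if the initial $\varphi^2$ moment is finite. Here we can take $\varphi_a=c\,m_a^{1/6}$. The theorem states that the number of clusters of type $a$ per particle converges in probability, as $N\to\infty$, to the unique global solution $n_a(\tau)$ of
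\begin{equation}
\frac{d}{d\tau}\sum_af_an_a=\frac12\sum_{a,b}K_{ab}(f_{a+b}-f_a-f_b)\,n_an_b ,
\label{smol}
\end{equation}
where $f$ is a test function. Because $K_{ab}\lesssim m_a+m_b$, the moments $M_k=\sum_am_a^kn_a$ stay finite and $M_1=1$. No mass escapes to infinite sizes, so the limit of $C_q$ exists and is
\begin{equation}
{\cal C}(\tau,x)=\sum_am_an_a(\tau)\,e^{-x/m_a}.
\label{C}
\end{equation}

The aging exponent is fixed by two one-time quantities, the number of clusters $M_0$ and the mean size $M_2$. We estimate them by the usual moment method \cite{Fournier}. From $K_{ab}\gtrsim(m_am_b)^{\beta-1/2}$, Jensen's inequality and H\"older's inequality,
\begin{equation}
-\dot M_0\gtrsim M_{\beta-1/2}^2\ge M_0^{3-2\beta},\qquad
\dot M_2\lesssim M_\beta M_{1+\beta}\le M_0^{1-\beta}M_2^\beta .
\end{equation}
The first inequality gives $M_0\lesssim(1+\tau)^{-\alpha}$ with $\alpha=1/(2-2\beta)$. The second then gives $M_2\lesssim(1+\tau)^\alpha$. Since $M_0M_2\ge1$, both bounds are sharp up to constants. Jensen's inequality and $e^{-x/m}\le m/x$ yield
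\begin{equation}
e^{-xM_0}\le{\cal C}(\tau,x)\le M_2/x .
\end{equation}
For $\beta=1/6$ this is Eq.~(\ref{res1}).

It remains to find the master curve for the truncated potential. In this case $R_{ab}=\kappa(1-\varepsilon_{ab})$ with $0\le\varepsilon_{ab}\lesssim1/(m_am_b)$, and $M_0$ is of order $\tau^{-1/2}$. For $p>0$ put $\chi_a=1-e^{-pm_a}$ and
\begin{equation}
F=\sum_a\chi_an_a,\qquad G=\sum_a\frac{\chi_an_a}{m_a},\qquad E=\sum_{a,b}\frac{\varepsilon_{ab}}{m_b}\chi_a\chi_bn_an_b .
\end{equation}
Equation (\ref{smol}) with $f=\chi$ reads $\partial_\tau F=-\kappa(FG-E)$, and $\partial_pG=M_0-F$. We introduce $w=\ln(F/M_0)$ and the clock $\mu=1+\kappa\int_0^\tau M_0\,d\tau'$, which is of order $\tau^{1/2}$. Then
\begin{equation}
\partial_\mu\partial_pw=e^w-1+\Sigma,\qquad \Sigma=M_0^{-1}\partial_p(E/F).
\label{wave}
\end{equation}
By Eq.~(\ref{vortex}), $W(p\mu)$ solves the same equation with $\Sigma=0$.

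The source $\Sigma$ is small. From $0\le\partial_p\ln\chi_a\le1/(e^p-1)$ and $E\lesssim pM_{-1}F$ we get $|\partial_p(E/F)|\lesssim M_{-1}\,p/(e^p-1)$. Hence $\|\Sigma\|\lesssim M_{-1}/M_0$, the norm being that of $L^2(dp)$. Moreover $-\dot M_0\gtrsim M_0M_{-1}$, so that for $\tau\ge2$
\begin{equation}
\int_\tau^{2\tau}M_{-1}\,d\tau'\lesssim1,\qquad
\int_1^\mu\|\Sigma\|\,d\mu'\lesssim\int_0^\tau M_{-1}\,d\tau'\lesssim\ln\tau .
\label{source}
\end{equation}

We now show that the difference $\psi=w-W(p\mu)$ grows too slowly to matter. Equation (\ref{vortex}) implies that $zW'$ decreases from 1 to 0. Thus $0<W'\le1/z$, $|W'-1/z|\le1$ and $\int_0^\infty(1-e^W)dz=1$. Also $\partial_pw-1/p$ is bounded near $p=0$, while $w$ and $\partial_pw$ decay exponentially at large $p$. It follows that $\psi$ has a finite limit at $p=0$ and vanishes at infinity, and that $\partial_p\psi$ and $e^w-e^W$ are square integrable. Subtracting the two equations gives
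\begin{equation}
\partial_\mu\partial_p\psi=\gamma\psi+\Sigma,\qquad \gamma=\int_0^1e^{\nu w+(1-\nu)W}d\nu .
\end{equation}
Both $w$ and $W$ increase with $p$, so $\gamma$ increases from 0 to 1. An integration by parts then yields
\begin{equation}
\frac{d}{d\mu}\|\partial_p\psi\|^2=-\int_0^\infty\psi^2\,\partial_p\gamma\,dp+2\int_0^\infty\Sigma\,\partial_p\psi\,dp\le2\|\Sigma\|\,\|\partial_p\psi\| .
\end{equation}
With Eq.~(\ref{source}) this gives $\|\partial_p\psi\|\lesssim\ln\tau$. Using $\psi(0)=-\ln(\omega\mu M_0)$ and the Cauchy-Schwarz inequality, we find for every $z>0$
\begin{equation}
\big|\ln[\omega\mu F(z/\mu)]-W(z)\big|=|\psi(z/\mu)-\psi(0)|\lesssim\sqrt{z}\,\tau^{-1/4}\ln\tau\ \to0 .
\label{conv}
\end{equation}

The functions $\mu F(z/\mu)$ are concave in $z$, so their derivatives converge as well:
\begin{equation}
\sum_am_an_a\,e^{-zm_a/\mu}\ \to\ \frac1\omega\frac{de^W}{dz}.
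\end{equation}
The right side tends to 1 as $z\to0$ and to 0 as $z\to\infty$. By the continuity theorem for Laplace transforms, the distribution of $m_a/\mu$ with weights $m_an_a$ converges to a probability distribution on $(0,\infty)$. Equation (\ref{C}) and the identity
\begin{equation}
e^{-x/m}=1-\int_0^\infty\sqrt{x/z}\,J_1(2\sqrt{xz})\,e^{-zm}\,dz
\end{equation}
now give ${\cal C}(\tau,\mu x)\to\Phi(x)$. The convergence is uniform in $x$, because these functions are monotone and $\Phi$ decreases continuously from 1 to 0.

Finally we determine the clock. We have
\begin{equation}
0\le\mu M_0-\mu F(z/\mu)=\mu\sum_an_ae^{-zm_a/\mu}\le\mu^2M_{-1}/z .
\end{equation}
By Eq.~(\ref{source}), the average of the last expression over $[\tau,2\tau]$ is $\lesssim1/z$. Letting $\tau\to\infty$ with the help of Eq.~(\ref{conv}), and then $z\to\infty$, we see that the average of $\mu M_0$ over $[\tau,2\tau]$ tends to $1/\omega$. Since $d\mu^2/d\tau=2\kappa\mu M_0$, summation over dyadic intervals gives $\mu^2/\tau\to2\kappa/\omega$. This completes the proof of Eq.~(\ref{res2}).

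Several conclusions follow. For the truncated potential, the result reads in the original variables
\begin{equation}
C_q(t_w,t_w+t)\simeq\Phi(t/t_r),\qquad t_r=\frac1{q^2}\sqrt{\frac{8\pi\rho r_ct_w}{\omega T}} .
\end{equation}
Since $t\ll t_w$ in our limit, this is the form (\ref{form}) with $C_q^{st}=0$ and $\ln h(t)\propto\sqrt t$. The scaling form proposed in Ref.~\cite{KB} thus holds exactly in this regime, with $h$, the prefactor and the master curve all determined, and independent of the composition and of $\epsilon_{ij}$ and $\sigma_{ij}$. For both potentials $\alpha<1$ persists as $\tau\to\infty$. The two exponents differ because the $r^{-6}$ tail lets the capture radius grow with the cluster masses, whereas a cutoff makes it saturate at $r_c$.

Some questions remain open. We have taken $N\to\infty$ after the dilute limit and have not shown that the two limits commute. For the full potential we have the exponent and the bounds (\ref{res1}), but no proof of convergence to a single curve. The plateau, the dependence on $T_i$ and the value $\alpha\approx0.88$ seen in the dense liquid lie outside our limit. A proof of these features would require control of the rearrangements inside a condensed region, which the inequality (\ref{virial}) has allowed us to avoid.

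\end{document}
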